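\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb, a4wide}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{A Khatri--\v{S}id\'ak inequality for general convex bodies and log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a convex body and let $f$ be a log-concave probability density in $\RR^n$, both with barycenter at the origin. We prove that
$$ \int_{CK} f \ \geq \ \prod_{j=1}^n \left( 1 - e^{-\sigma_j} \right), $$
where $\sigma_1^2,\ldots,\sigma_n^2$ are the eigenvalues of $\Cov(f)^{-1} \Cov(K)$ and $C$ is a universal constant. Thus, up to the value of $C$, a box and a product measure form the worst pair with given covariance matrices. There is a matching inequality for the polar body, and the bounds multiply when any number of bodies are intersected. The Gaussian form of the inequality contains the slicing theorem and the optimal $M$- and $M^*$-estimates in the isotropic position. It also extends Gluskin's volume bound from convex hulls of points to convex hulls of arbitrary convex sets.
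\end{abstract}

\section{Introduction}

Let $K \subseteq \RR^n$ be a convex body and let $f$ be a log-concave probability density in $\RR^n$. Assume that both are {\it centered}, i.e., have their barycenter at the origin. Write $\Cov(f)$ for the covariance matrix of $f$ and $\Cov(K)$ for that of the uniform distribution on $K$. If we know only these two matrices, how small can $\int_K f$ be?

\smallbreak
Several of the main problems of high-dimensional convexity are special cases of this question. When $f$ is a Gaussian density of very large variance, we are asking whether
\begin{equation}
|K| \geq c^n \sqrt{\det \Cov(K)}, \label{eq_slicing}
\end{equation}
where $|K|$ is the volume of $K$. This is Bourgain's slicing problem \cite{Bou}, solved by Klartag and Lehec \cite{KL} following the work of Guan \cite{Guan}. At the other extreme, one asks which dilates of $K$ and of its polar body $K^{\circ}$ have Gaussian measure $1/2$ when $\Cov(K) = I$. The optimal answers are the $M$-estimate of Bizeul and Klartag \cite{BK} and the $M^*$-estimate of Bizeul \cite{Biz}, both in combination with \cite{Let}. Paouris and Pathak \cite{PP} obtained optimal mean width and metric entropy estimates using a different position, that of maximal Gaussian measure.

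\smallbreak
Convexity is essential in (\ref{eq_slicing}). The example of Klartag and Koldobsky \cite{KK}, sharpened by Klartag and Livshyts \cite{KLiv}, yields a convex body of volume one carrying an even density whose covariance is at least $c n I$. A variant in \cite{KK} has uniformly subexponential tails and covariance at least $c \sqrt{n} I$.

\smallbreak
In this note we answer the question for all pairs of covariance matrices, up to a universal dilation of the body.

\begin{theorem} \label{thm_one}
Let $K \subseteq \RR^n$ be a centered convex body and let $f$ be a centered, log-concave probability density in $\RR^n$. Let $\sigma_1,\ldots,\sigma_n$ be the square roots of the eigenvalues of $\Cov(f)^{-1} \Cov(K)$. Then
$$ \int_{CK} f \ \geq \ \prod_{j=1}^n \left( 1 - e^{-\sigma_j} \right), $$
where $C > 0$ is a universal constant.
\end{theorem}

If $K$ is a coordinate box and $f$ is a product of two-sided exponential densities, then equality holds with $C = 1/\sqrt{6}$. The right-hand side is therefore optimal for every choice of $\sigma_1,\ldots,\sigma_n$. Note that there is no factor $c^n$ in the inequality, so it remains informative when the integral is close to one. For instance, any two centered convex bodies $K, T \subseteq \RR^n$ with the same covariance matrix satisfy
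$$ |T \cap t K| \geq \left( 1 - e^{-ct} \right)^n |T| \qquad \qquad (t > 0). $$

Theorem \ref{thm_one} is a special case of an inequality for many bodies, each of which may also be a polar body. The following definition covers both possibilities.

\begin{definition} \label{def_adm}
Let $L \subseteq \RR^n$ be a convex body and let $\Sigma$ be a positive-definite matrix. The pair $(L, \Sigma)$ is admissible if one of the following holds:
\begin{enumerate}
\item[(i)] $L$ contains the support of a centered, log-concave probability density with covariance $\Sigma$;
\item[(ii)] $L = n K^{\circ}$ and $\Sigma = \Cov(K)^{-1}$ for some centered convex body $K \subseteq \RR^n$.
\end{enumerate}
\end{definition}

If $(L, \Sigma)$ is admissible, then so is $(TL, T \Sigma T^*)$ for any invertible linear map $T$. We write $L^s = L \cap (-L)$, and for $\sigma > 0$ we set
$$ F_1(\sigma) = 1 - e^{-\sigma}, \qquad \qquad F_2(\sigma) = \frac{1}{\sqrt{2 \pi}} \int_{-\sigma}^{\sigma} e^{-t^2/2} dt. $$

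\begin{theorem} \label{thm_main}
For $i = 1,\ldots,N$ let $(L_i, \Sigma_i)$ be an admissible pair in $\RR^{n_i}$, and let $Y_i$ be a centered random vector in $\RR^{n_i}$ with an invertible covariance matrix. Let $\sigma_{i1},\ldots,\sigma_{i n_i}$ be the square roots of the eigenvalues of $\Cov(Y_i)^{-1} \Sigma_i$. If the joint distribution of $(Y_1,\ldots,Y_N)$ is log-concave, then
$$ \PP \left( Y_i \in C L_i^s \ \text{ for all } i \right) \ \geq \ \prod_{i=1}^N \prod_{j=1}^{n_i} F_1(\sigma_{ij}), $$
where $C > 0$ is a universal constant. If the joint distribution is Gaussian, then the same holds with $F_2$ in place of $F_1$.
\end{theorem}

The joint distribution may be supported on a subspace, so the $Y_i$ are allowed to coincide. When it is Gaussian and all of the $n_i$ equal one, Theorem \ref{thm_main} is the inequality of Khatri \cite{Kh} and \v{S}id\'ak \cite{Si}, up to the constant. Next, write $\gamma_n$ for the standard Gaussian measure in $\RR^n$. For a centered convex body $K$ whose covariance has eigenvalues $\sigma_1^2,\ldots,\sigma_n^2$, the theorem gives
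\begin{equation}
\gamma_n(C K) \geq \prod_{j=1}^n F_2(\sigma_j) \qquad \text{and} \qquad \gamma_n(C n K^{\circ}) \geq \prod_{j=1}^n F_2(1/\sigma_j). \label{eq_box}
\end{equation}
Shrinking $K$ to a point, we recover (\ref{eq_slicing}). When the $\sigma_j$ are all equal and the right-hand side is $1/2$, the two inequalities are the $M$- and $M^*$-estimates mentioned above.

\smallbreak
The volume of the body in \cite{KK} is estimated by Gluskin's argument \cite{Glu}, which applies the Khatri--\v{S}id\'ak inequality to the vertices; see also \cite{BP, CP}. Theorem \ref{thm_main} allows us to replace the vertices by convex sets of any dimensions and in any positions.

\begin{corollary} \label{cor_hull}
Let $K_1,\ldots,K_N \subseteq \RR^n$ be compact, convex sets of positive dimension, each centered relative to its affine hull. Let $r_1 \geq r_2 \geq \ldots$ be the list of the numbers $\dim(K_i) \sqrt{\lambda}$, where $1 \leq i \leq N$ and $\lambda$ runs over the non-zero eigenvalues of $\Cov(K_i)$, with multiplicity. Then the convex hull $H$ of $\pm K_1,\ldots,\pm K_N$ satisfies
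$$ |H|^{1/n} \leq \frac{C}{n} \cdot \max_{k} \ r_k \sqrt{\log (2 + k/n)}. $$
\end{corollary}

We do not determine the best constant in Theorem \ref{thm_main}. For centrally-symmetric $K$, the value $C = 1/\sqrt{3}$ in the first inequality of (\ref{eq_box}) would imply the conjecture that the cube has the largest isotropic constant among such bodies. Our method does not reach it.

\smallbreak
The main external input is the following bound of Letwin \cite[Theorem 1.2 and the proof of Theorem 1.1]{Let}; see also Chen and Klartag \cite{CK} and \cite[Appendix A]{Biz}.

\begin{theorem}[Letwin] \label{thm_letwin}
Let $\xi$ be a centered, log-concave random vector in $\RR^n$ with identity covariance. Then for any unit vector $u$,
$$ \left\| \EE \langle \xi, u \rangle \, \xi \otimes \xi \right\|_{HS}^2 \leq 8. $$
\end{theorem}

In Section \ref{sec_process} we run Eldan's stochastic localization \cite{Eld} at a speed for which the covariance matrix and its inverse obey the same estimate. The use of trace potentials and of the symmetry of third moments follows \cite{Guan}; see also \cite{KL2}. In Section \ref{sec_gauss} we bound the distance from a Gaussian vector to $L^s$ and convert this into a bound on the measure. Section \ref{sec_general} treats general log-concave measures.

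Comparisons of Gaussian and log-concave vectors through stochastic localization go back to \cite{EL, BK}. The closest precedent for Proposition \ref{prop_dist} that we know is in \cite{PP}, where such a comparison is made with a Euclidean error term; see also \cite{RH}. Lemma \ref{lem_measure} is an entropic form of the Gaussian shifting argument used for small ball probabilities, for which see \cite{KuLi, Mou, GLS}. We rely on neither the slicing theorem nor the $M$- and $M^*$-estimates.

\medskip
The letters $c, C, C_1$ etc. denote positive universal constants, which may change from line to line. We write $G$ for a standard Gaussian vector, $T^*$ for the transpose of $T$, and $\dist$ for the Euclidean distance. Inequalities between symmetric matrices are in the sense of quadratic forms. The gauge of $K$ is $\| \cdot \|_K$, and $K^{\circ} = \{ y \, ; \, \langle x, y \rangle \leq 1 \text{ for all } x \in K \}$.

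\section{The covariance process and its inverse} \label{sec_process}

Let $\mu$ be a centered probability measure on $\RR^n$ with a log-concave density $p_0$, and let $(W_t)$ be a standard Brownian motion in $\RR^n$. Consider the probability measures $\mu_t$ with densities
$$ p_t(x) = Z_t^{-1} \exp \left( \langle \theta_t, x \rangle - \langle Q_t x, x \rangle / 2 \right) p_0(x), $$
where $Z_t$ is the normalizing factor. Write $a_t$ for the barycenter of $\mu_t$ and $A_t$ for its covariance matrix. The parameters start from $\theta_0 = 0$ and $Q_0 = 0$, and they solve
\begin{equation}
d \theta_t = J_t \, dW_t + J_t^2 a_t \, dt, \qquad dQ_t = J_t^2 \, dt, \qquad \text{where} \quad J_t = (I + A_t)^{-1}. \label{eq_sde}
\end{equation}
In the appendix we check that the solution exists for all times and that $\EE \mu_t = \mu$. Note that $0 < Q_t \leq I$ for $0 < t \leq 1$. As usual (see \cite{Eld, LV}), It\^o's formula gives
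\begin{equation}
d p_t(x) = p_t(x) \langle x - a_t, J_t \, dW_t \rangle, \qquad \qquad d a_t = A_t J_t \, dW_t, \label{eq_da}
\end{equation}
and
\begin{equation}
d A_t = \int (x - a_t) \otimes (x - a_t) \, \langle x - a_t, J_t \, dW_t \rangle \, d\mu_t(x) \, - \, A_t^2 J_t^2 \, dt. \label{eq_dA}
\end{equation}

\begin{lemma} \label{lem_potential}
Let $(S_t)$ be either of the processes $(A_t)$ and $(A_t^{-1})$. If $S_0 \geq I$, then for $0 \leq t \leq 1$,
$$ \EE \Tr \left[ S_t^{-2} e^{-S_t} \right] \leq C \Tr e^{-S_0/13}. $$
\end{lemma}

\begin{proof}
We omit the subscript $t$. Set $\xi = A^{-1/2}(x - a)$ and $H(u) = \int \langle \xi, u \rangle \, \xi \otimes \xi \, d\mu_t(x)$. The matrix
$$ V = A^{1/2} J = \left( A^{1/2} + A^{-1/2} \right)^{-1} $$
does not change when $A$ is replaced by $A^{-1}$. By (\ref{eq_dA}) and It\^o's formula,
\begin{align*}
dA & = A^{1/2} H(V dW) A^{1/2} - A^2 J^2 \, dt, \\
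dA^{-1} & = - A^{-1/2} H(V dW) A^{-1/2} + \Big( J^2 + A^{-1/2} \sum_k H(V e_k)^2 A^{-1/2} \Big) dt,
\end{align*}
where $(e_k)$ is any orthonormal basis. Thus in both cases,
\begin{equation}
dS = \pm S^{1/2} H(V dW) S^{1/2} + B \, dt \label{eq_dS}
\end{equation}
with $V^2 = S (I + S)^{-2}$ and $B \geq - S^2 (I + S)^{-2}$.

Let $\beta = \beta_t = (13 - 12 t)^{-1}$, so that $\beta \leq 1$ and $\beta' = 12 \beta^2$, and put $g_t(s) = s^{-2} e^{-\beta s}$. Abbreviate $g = g_t$. We have $g' < 0$, while $g''$ is positive and decreasing. Write $g^{[2]}(s,r) = (g'(r) - g'(s)) / (r - s)$, with $g^{[2]}(s,s) = g''(s)$. For $0 < s \leq r$, the decomposition $r = s + (r - s)$ gives
$$ s r \, g^{[2]}(s,r) \leq s^2 g''(s) - s g'(s) = \left( 8 + 5 \beta s + \beta^2 s^2 \right) s^{-2} e^{-\beta s}. $$
The last expression is decreasing in $s$. Consequently, for any three positive numbers $s_i, s_j, s_k$ with minimum $m$,
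\begin{equation}
s_i s_j \, g^{[2]}(s_i, s_j) \, \frac{s_k}{(1 + s_k)^2} \leq \frac{8 + 5 \beta m + \beta^2 m^2}{1 + m} \, g(m) \leq (8 + \beta^2 m) g(m). \label{eq_three}
\end{equation}

Let $s_1,\ldots,s_n$ be the eigenvalues of $S$, let $(e_k)$ be a corresponding orthonormal eigenbasis, and set $H_{ijk} = \langle H(e_k) e_i, e_j \rangle$. This tensor is symmetric in all three indices, and $\sum_{j,k} H_{ijk}^2 \leq 8$ for each $i$ by Theorem \ref{thm_letwin}. The second derivative of $\Tr g(S)$ in the direction of a symmetric matrix $X$ equals $\sum_{i,j} g^{[2]}(s_i,s_j) X_{ij}^2$. By (\ref{eq_dS}) and (\ref{eq_three}), the second-order term in It\^o's formula for $\Tr g_t(S_t)$ is therefore
$$ \frac{1}{2} \sum_{i,j,k} H_{ijk}^2 \, s_i s_j \, g^{[2]}(s_i, s_j) \, \frac{s_k}{(1 + s_k)^2} \leq \frac{3 \cdot 8}{2} \sum_i (8 + \beta^2 s_i) g(s_i). $$
The drift in (\ref{eq_dS}) contributes
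$$ \Tr [ g'(S) B ] \leq \sum_i \left( \frac{2}{s_i} + \beta \right) \frac{s_i^2}{(1 + s_i)^2} \, g(s_i) \leq \sum_i g(s_i). $$
The time derivative of $g_t$ contributes $-12 \beta^2 \sum_i s_i g(s_i)$. The sum of the three terms is at most $97 \Tr g(S)$. Hence $e^{-97 t} \Tr g_t(S_t)$ is a non-negative local supermartingale, and by Fatou's lemma,
\begin{equation*}
\EE \Tr \left[ S_t^{-2} e^{-S_t} \right] \leq \EE \Tr g_t(S_t) \leq e^{97} \Tr g_0(S_0) \leq e^{97} \Tr e^{-S_0/13}. \qedhere
\end{equation*}
\end{proof}

\section{The Gaussian measure of a convex body} \label{sec_gauss}

Our goal in this section is Proposition \ref{prop_gauss}, which treats one body and the Gaussian measure. We begin by constructing a martingale in a dilate of the body that moves like a Brownian motion in all but a few directions.

\begin{lemma} \label{lem_martingale}
Let $(L, \Sigma)$ be an admissible pair in $\RR^n$ with $\Sigma \geq I$. Then there is a bounded, continuous, adapted process $(\Gamma_t)_{0 \leq t \leq 1}$ of $n \times n$ matrices such that
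$$ \int_0^1 \Gamma_t \, dW_t \in 3 L \qquad \text{almost surely}, $$
and such that the number $k_t$ of singular values of $\Gamma_t$ smaller than $1/2$ satisfies $\EE k_t \leq C \Tr e^{-\Sigma/13}$.
\end{lemma}

\begin{proof}
In case (i) of Definition \ref{def_adm}, let $\mu$ be the given measure on $L$. Set $S_t = A_t$ and $\Gamma_t = A_t J_t$. By (\ref{eq_da}), the stochastic integral equals $a_1 \in L \subseteq 3L$. Moreover, $k_t$ is the number of eigenvalues of $S_t$ that are smaller than one.

In case (ii), let $\mu$ have density proportional to $e^{-m \|x\|_K}$, where $m = \sqrt{(n+1)(n+2)} \leq 3n$. This is the law of $\eta X / m$, where $X$ is uniform in $K$ and $\eta$ is an independent Gamma variable of shape $n+1$. Since $\EE \eta^2 = m^2$, the measure $\mu$ is centered and has covariance $\Cov(K)$. Set $S_t = A_t^{-1}$. The identity $\int \nabla p_t = 0$ reads
$$ \theta_t - Q_t a_t = m \int \nabla \| x \|_K \, d\mu_t(x). $$
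The gradient of the gauge belongs to $K^{\circ}$ almost everywhere, so this vector lies in $m K^{\circ} \subseteq 3L$. By (\ref{eq_sde}) and (\ref{eq_da}),
$$ d (\theta_t - Q_t a_t) = \Gamma_t \, dW_t, \qquad \text{where} \quad \Gamma_t = J_t - Q_t A_t J_t. $$
Suppose that $x$ is in the span of the eigenvectors of $A_t$ with eigenvalues at most $1/3$. Then $|J_t x| \geq 3|x|/4$ and $|Q_t A_t J_t x| \leq |x|/4$, and hence $|\Gamma_t x| \geq |x|/2$.

In both cases $S_0 = \Sigma$, and $k_t$ is at most the number of eigenvalues of $S_t$ that are smaller than $3$. Thus $k_t \leq 9 e^3 \Tr [S_t^{-2} e^{-S_t}]$, and we conclude by Lemma \ref{lem_potential}.
\end{proof}

The matrices $\Gamma_t$ need not be close to the identity, even in the good directions. We remove the excess by conditioning on an auxiliary Brownian motion. The same step places the resulting point in both $9L$ and $-9L$.

\begin{proposition} \label{prop_dist}
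Let $(L, \Sigma)$ be an admissible pair in $\RR^n$ with $\Sigma \geq I$. Then
$$ \EE \dist^2(G, 9 L^s) \leq C \Tr e^{-\Sigma/13}. $$
\end{proposition}

\begin{proof}
Let $(W, \Gamma)$ be as in Lemma \ref{lem_martingale}, let $(W', \Gamma')$ be an independent copy, and let $W''$ be a third Brownian motion, independent of both. Write
$$ M_t = \int_0^t \Gamma_s \, dW_s, \qquad \qquad M_t' = \int_0^t \Gamma_s' \, dW_s'. $$
Let $E_t$ be the span of the eigenvectors of $\Gamma_t \Gamma_t^*$ with eigenvalues at least $1/4$, and define $E_t'$ similarly. Let $P_t$ be the orthogonal projection onto $E_t \cap E_t'$. Then $\EE \Tr (I - P_t) \leq 2 \EE k_t$.

Using Moore--Penrose inverses, set $R_t = \Gamma_t^{+} P_t / 3$ and $R_t' = - (\Gamma_t')^{+} P_t / 3$. These are predictable matrices of operator norm at most $2/3$, and
\begin{equation}
3 \Gamma_t R_t = - 3 \Gamma_t' R_t' = P_t. \label{eq_cov}
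\end{equation}
By L\'evy's characterization, the formula
$$ dB_t = R_t^* \, dW_t + (R_t')^* \, dW_t' + \left( I - R_t^* R_t - (R_t')^* R_t' \right)^{1/2} dW_t'' $$
defines a standard Brownian motion in the joint filtration. Put $N_t = \int_0^t P_s \, dB_s$. By (\ref{eq_cov}), the square-integrable martingales $3M - N$ and $-3M' - N$ have zero covariation with $B$.

Let $\mathcal G$ be the $\sigma$-algebra generated by $(B_t)_{0 \leq t \leq 1}$. Every square-integrable, $\mathcal G$-measurable random variable is a constant plus a stochastic integral against $B$. It is therefore orthogonal to the coordinates of $3M_1 - N_1$ and of $-3M_1' - N_1$. Hence
$$ X := \EE (N_1 \,|\, \mathcal G) = 3 \, \EE (M_1 \,|\, \mathcal G) = - 3 \, \EE (M_1' \,|\, \mathcal G). $$
Since $M_1, M_1' \in 3L$ and $L$ is convex, we have $X \in 9 L^s$. Finally, $B_1$ is a $\mathcal G$-measurable standard Gaussian vector, and
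\begin{equation*}
\EE |B_1 - X|^2 \leq \EE |B_1 - N_1|^2 = \int_0^1 \EE \Tr (I - P_t) \, dt \leq C \Tr e^{-\Sigma/13}. \qedhere
\end{equation*}
\end{proof}

The next lemma converts a bound on the distance into a bound on the measure. We state it for all log-concave vectors, since it is needed again in Section \ref{sec_general}.

\begin{lemma} \label{lem_measure}
Let $Y$ be a centered, log-concave random vector in $\RR^n$, and let $T_1, T_2 \subseteq \RR^n$ be centrally-symmetric convex bodies. Suppose that $U$ is a function of $Y$ with $Y - U \in T_1$ almost surely. Then for any positive-definite matrix $D$,
$$ \PP (Y \in 2 T_1 + T_2) \geq \PP (D^{1/2} G \in T_2) \cdot \exp \left( - \tfrac{1}{2} \EE |D^{-1/2} U|^2 \right). $$
\end{lemma}

\begin{proof}
Write $\nu$ for the law of $Y$ and $\gamma$ for the law of $D^{1/2} G$. Let $\xi$ be independent of $Y$, with the law $\gamma$ conditioned on $T_2$, and set $V = U + \xi$. Since $\EE \xi = 0$, the conditional law of $V$ given $Y$ has relative entropy
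$$ - \log \gamma(T_2) + |D^{-1/2} U|^2 / 2 $$
with respect to $\gamma$. The mutual information $I(Y;V)$ is at most the expectation of this quantity.

On the other hand, $I(Y;V)$ is the expected relative entropy, with respect to $\nu$, of the conditional law of $Y$ given $V$. This conditional law is supported in $V + T_1 + T_2$. By Pr\'ekopa's theorem, $v \mapsto \nu(v + T_1 + T_2)$ is log-concave. Jensen's inequality thus gives
$$ I(Y;V) \geq - \EE \log \nu(V + T_1 + T_2) \geq - \log \nu(\EE V + T_1 + T_2). $$
As $Y$ is centered, $\EE V = - \EE (Y - U) \in T_1$. Hence $\EE V + T_1 + T_2 \subseteq 2 T_1 + T_2$, and the lemma follows by comparing the two bounds for $I(Y;V)$.
\end{proof}

\begin{proposition} \label{prop_gauss}
Let $(L, \Sigma)$ be an admissible pair in $\RR^n$ with $\Sigma \geq I$. Then
$$ \gamma_n(36 L^s) \geq \exp \left( - C \Tr e^{-\Sigma/13} \right). $$
\end{proposition}

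\begin{proof}
Set $\phi(t) = - \log \gamma_n(36 t L^s)$ for $t \geq 1$. Apply Lemma \ref{lem_measure} with
$$ Y = G, \qquad T_1 = 9 t L^s, \qquad T_2 = 18 t L^s, \qquad D = I/16, $$
taking $Y - U$ to be the point of $T_1$ nearest to $Y$. By Proposition \ref{prop_dist} for the pair $(tL, t^2 \Sigma)$,
$$ \phi(t) \leq \phi(2t) + 8 \, \EE \dist^2(G, 9 t L^s) \leq \phi(2t) + C \Tr e^{-t^2 \Sigma / 13}. $$
The origin is an interior point of $L$, so $\phi(t) \rightarrow 0$ as $t \rightarrow \infty$. Summing over $t = 2^k$ and using $\Sigma \geq I$, we obtain
\begin{equation*}
\phi(1) \leq C \sum_{k=0}^{\infty} \Tr e^{-4^k \Sigma / 13} \leq C_1 \Tr e^{-\Sigma/13}. \qedhere
\end{equation*}
\end{proof}

\section{General log-concave measures} \label{sec_general}

We need three known facts about Gaussian measures.
\begin{enumerate}
\item[(a)] (Harg\'e \cite{Har}) Suppose that $Q$ is positive-definite and that the density of $X$ is the product of $e^{-\langle Qx,x \rangle/2}$ and a log-concave function. Then $\EE \varphi(X - \EE X) \leq \EE \varphi(Q^{-1/2} G)$ for every convex function $\varphi$.
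\item[(b)] (Royen \cite{Roy}) For centrally-symmetric convex sets $T_1,\ldots,T_N \subseteq \RR^n$ we have $\gamma_n(\bigcap_i T_i) \geq \prod_i \gamma_n(T_i)$.
\item[(c)] (Talagrand \cite{Tal}) For a closed set $T \subseteq \RR^n$ we have $\EE \dist^2(G, T) \leq - 2 \log \gamma_n(T)$. This is the transportation inequality for $\gamma_n$ conditioned on $T$.
\end{enumerate}
We also use that, for convex $\varphi$, the expectation $\EE \varphi(D^{1/2} G)$ is non-decreasing in the positive semi-definite matrix $D$. This follows from Jensen's inequality.

\begin{lemma} \label{lem_compare}
Let $Y$ be a centered random vector with a log-concave density in a subspace $E \subseteq \RR^n$. Suppose that its covariance $\Lambda$, as an operator on $E$, satisfies $\Lambda \leq I$. Then for any convex body $T \subseteq \RR^n$,
$$ \EE \dist^2(Y, 3T) \leq 18 \, \EE \dist^2(G, T) + C \Tr e^{-\Lambda^{-1}/13}, $$
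where $G$ is a standard Gaussian vector in $\RR^n$.
\end{lemma}

\begin{proof}
Run the process of Section \ref{sec_process} in $E$, starting from the law of $Y$. Since matrix inversion is operator convex,
$$ Q_1^{-1} \leq \int_0^1 (I + A_t)^2 \, dt \leq 4 I + \Delta, \qquad \text{where} \quad \Delta = \int_0^1 \left( (I + A_t)^2 - 4I \right)_+ dt. $$
For $\lambda > 0$ we have $((1 + \lambda)^2 - 4)_+ \leq 4 e \lambda^2 e^{-1/\lambda}$. Lemma \ref{lem_potential} with $S_t = A_t^{-1}$ therefore shows that $\EE \Tr \Delta \leq C \Tr e^{-\Lambda^{-1}/13}$.

Let $G_1, G_2$ be standard Gaussian vectors in $E$, independent of each other and of the process. The function $\varphi = \dist^2(\cdot, 3T)$ is convex, and $\sqrt{\varphi}$ is $1$-Lipschitz. We use the identity $\EE \mu_1 = \mu$ and apply (a) to $\mu_1$, obtaining
$$ \EE \varphi(Y) \leq \EE \varphi \left( a_1 + 2 G_1 + \Delta^{1/2} G_2 \right) \leq 2 \, \EE \varphi(a_1 + 2 G_1) + 2 \, \EE \Tr \Delta. $$
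We finish with an argument of Maurey, as in \cite{EL}. Recall that $a_1 = \int_0^1 \Gamma_t \, dW_t$ with $0 \leq \Gamma_t = A_t J_t \leq I$. For an independent Brownian motion $W'$ in $E$, both vectors
$$ a_1 \pm \int_0^1 (I - \Gamma_t^2)^{1/2} \, dW_t' $$
are standard Gaussian in $E$, and their average is $a_1$. By convexity,
\begin{equation*}
\EE \varphi(a_1 + 2 G_1) \leq \EE \varphi(\sqrt{5} \, G_1) \leq \EE \varphi(3 G) = 9 \, \EE \dist^2(G, T). \qedhere
\end{equation*}
\end{proof}

It remains to choose one Gaussian measure that fits the log-concave vector and all of the bodies at once.

\begin{proof}[{\bf Proof of Theorem \ref{thm_main}}]
Let $\alpha = 2$ in the Gaussian case and $\alpha = 1$ in the general case. We may write the $Y_i$ as linear images of a single centered, log-concave vector $Y$ in some $\RR^n$, with identity covariance. In the Gaussian case $Y$ is standard Gaussian. Apply $\Cov(Y_i)^{-1/2}$ to $Y_i$ and to the pair $(L_i, \Sigma_i)$, which does not change the numbers $\sigma_{ij}$. We may then identify $\RR^{n_i}$ with a subspace $E_i \subseteq \RR^n$ so that $Y_i = P_i Y$, where $P_i: \RR^n \rightarrow E_i$ is the orthogonal projection. Passing to a marginal, we may assume that the $E_i$ span $\RR^n$. Define
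$$ T = \left\{ x \in \RR^n \, ; \, P_i x \in L_i^s \ \text{ for all } i \right\}, \qquad \qquad q = \sum_{i,j} e^{-\sigma_{ij}^{\alpha} / 13}. $$
Then $T$ is a centrally-symmetric convex body. We shall prove that
\begin{equation}
\PP (Y \in 252 \, T) \geq e^{-C_1 q} \prod_{i,j} \min \{ \sigma_{ij}, 1 \}. \label{eq_goal}
\end{equation}

{\it The auxiliary Gaussian measure.} Order the eigenvalues so that $\sigma_{i1} \leq \ldots \leq \sigma_{i n_i}$, and let $u_{i1},\ldots,u_{i n_i} \in E_i$ be corresponding orthonormal eigenvectors of $\Sigma_i$. List all of the vectors $u_{ij}$ in non-decreasing order of $\sigma_{ij}$. Apply the Gram--Schmidt procedure to this list, skipping any vector that lies in the span of its predecessors. We obtain an orthonormal basis $e_1,\ldots,e_n$ of $\RR^n$ and a sublist $\tau_1 \leq \ldots \leq \tau_n$ of the numbers $\sigma_{ij}$ such that
\begin{equation}
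u_{ij} \in \mathrm{span} \{ e_{\ell} \, ; \, \tau_{\ell} \leq \sigma_{ij} \} \qquad \text{for all } i,j. \label{eq_flag}
\end{equation}
Diagonal matrices will refer to this basis. Set
$$ d(\tau) = \tau^2 \max\{ \tau, 1 \}^{-\alpha} \qquad \text{and} \qquad D = \diag \left( d(\tau_1),\ldots,d(\tau_n) \right). $$

Fix $i$ and $j$, and abbreviate $s = \sigma_{ij}$. Write $\Pi_r$ for the orthogonal projection onto the span of $\{ e_{\ell} \, ; \, \tau_{\ell} \leq r \}$. By (\ref{eq_flag}) and the orthonormality of $u_{i1},\ldots,u_{i n_i}$,
\begin{align*}
M_{ij} := \sum_{k \geq j} \sigma_{ik}^{-2} \, u_{ik} \otimes u_{ik} & = \int_s^{\infty} \frac{2}{r^3} \sum_{k \geq j, \ \sigma_{ik} \leq r} u_{ik} \otimes u_{ik} \, dr \\
& \leq \int_s^{\infty} \frac{2}{r^3} \, \Pi_r \, dr = \diag \left( \max \{ s, \tau_{\ell} \}^{-2} \right).
\end{align*}
The function $d(\tau)$ is non-decreasing, while $d(\tau)/\tau^2$ is non-increasing. Hence the operator norm of $D^{1/2} M_{ij} D^{1/2}$ is at most $\max\{ s, 1 \}^{-\alpha}$. Since $M_{i1} - M_{ij}$ has rank $j-1$, the same bound holds for the $j$-th largest eigenvalue of
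$$ D^{1/2} M_{i1} D^{1/2} = D^{1/2} P_i^* \Sigma_i^{-1} P_i D^{1/2}. $$
Let $D_i = P_i D P_i^*$ be the covariance of $P_i D^{1/2} G$. The non-zero eigenvalues of the last matrix are those of $D_i \Sigma_i^{-1}$. Thus the $j$-th smallest eigenvalue of $D_i^{-1/2} \Sigma_i D_i^{-1/2}$ is at least $\max \{ \sigma_{ij}, 1 \}^{\alpha}$. Proposition \ref{prop_gauss}, applied to the body $D_i^{-1/2} L_i$, now gives
$$ \PP \left( P_i D^{1/2} G \in 36 L_i^s \right) \geq \exp \Big( - C \sum_j e^{-\sigma_{ij}^{\alpha}/13} \Big). $$
By (b),
\begin{equation}
\PP \left( D^{1/2} G \in 36 \, T \right) \geq e^{-Cq}. \label{eq_D}
\end{equation}
Set $\tilde{D} = \diag(\max\{ d(\tau_{\ell}), 1 \})$, so that $\tilde{D} \geq D$ and $\tilde{D} \geq I$. The density of $\tilde{D}^{1/2} G$ is everywhere at least $(\det D / \det \tilde{D})^{1/2}$ times that of $D^{1/2} G$. Therefore
\begin{equation}
\PP \left( \tilde{D}^{1/2} G \in 36 \, T \right) \geq e^{-Cq} \prod_{\ell} \min \{ \tau_{\ell}, 1 \} \geq e^{-Cq} \prod_{i,j} \min \{ \sigma_{ij}, 1 \}. \label{eq_Dtilde}
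\end{equation}
When $\alpha = 2$ we have $\tilde{D} = I$, and (\ref{eq_goal}) follows in the Gaussian case.

\smallbreak
{\it The log-concave case.} Let $\alpha = 1$. Write $Y = Y' + Y''$, where $Y'$ is the projection of $Y$ onto the span of $\{ e_{\ell} \, ; \, \tau_{\ell} > 1 \}$. Then
$$ \EE |Y''|^2 = \# \{ \ell \, ; \, \tau_{\ell} \leq 1 \} \leq Cq. $$
The vector $D^{-1/2} Y'$ is log-concave, and its covariance has the eigenvalues $1/\tau_{\ell} < 1$. By Lemma \ref{lem_compare}, fact (c) and (\ref{eq_D}),
$$ \EE \dist^2 \left( D^{-1/2} Y', \, 108 D^{-1/2} T \right) \leq 18 \, \EE \dist^2 \left( G, \, 36 D^{-1/2} T \right) + C \sum_{\ell} e^{-\tau_{\ell}/13} \leq C q. $$
Thus $Y' = X + U'$, where $X \in 108 \, T$ is a function of $Y$ and $\EE |D^{-1/2} U'|^2 \leq Cq$. The vector $U = U' + Y''$ satisfies $Y - U \in 108 \, T$ and $\EE |\tilde{D}^{-1/2} U|^2 \leq Cq$. Apply Lemma \ref{lem_measure} with $T_1 = 108 \, T$, $T_2 = 36 \, T$ and the matrix $\tilde{D}$. Together with (\ref{eq_Dtilde}), this proves (\ref{eq_goal}).

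\smallbreak
{\it Rescaling.} Let $R \geq e^{C_1}$ be a constant. Applying (\ref{eq_goal}) to the pairs $(R L_i, R^2 \Sigma_i)$, we see that the theorem holds with $C = 252 R$ provided that
\begin{equation}
\min \{ R \sigma, 1 \} \cdot \exp \left( - C_1 e^{-(R \sigma)^{\alpha}/13} \right) \geq F_{\alpha}(\sigma) \qquad \text{for all } \sigma > 0. \label{eq_scalar}
\end{equation}
If $\sigma \leq e^{-C_1}$, then the left-hand side is at least $\sigma$, and $\sigma \geq F_{\alpha}(\sigma)$. If $\sigma > e^{-C_1}$, then $R \sigma > 1$, and for a sufficiently large universal constant $R$,
$$ C_1 e^{-(R \sigma)^{\alpha}/13} \leq c \, e^{-\sigma^{\alpha}} \leq 1 - F_{\alpha}(\sigma) \leq - \log F_{\alpha}(\sigma). $$
This proves (\ref{eq_scalar}).
\end{proof}

Theorem \ref{thm_one} is the case $N = 1$ with the pair $(K, \Cov(K))$. The polar form of the inequality is also optimal up to the constant: when $K$ is a linear image of the cross-polytope, $n K^{\circ}$ is a parallelepiped whose covariance is within a universal factor of $\Cov(K)^{-1}$.

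\begin{proof}[{\bf Proof of Corollary \ref{cor_hull}}]
We may assume that $H$ has a non-empty interior. Let $E_i$ be the span of $K_i$, let $n_i$ be its dimension, and let $P_i$ be the orthogonal projection onto $E_i$. Taking the polar of $K_i$ within $E_i$, we have
$$ H^{\circ} = \left\{ x \in \RR^n \, ; \, P_i x \in (K_i^{\circ})^s \ \text{ for all } i \right\}. $$
The pairs $(K_i^{\circ}, n_i^{-2} \Cov(K_i)^{-1})$ are admissible in $E_i$. Set $R = 2 \max_k r_k \sqrt{\log(2 + k/n)}$, and apply the Gaussian case of Theorem \ref{thm_main} with $Y_i = P_i G / R$. Since $F_2(\sigma) \geq 1 - e^{-\sigma^2/2}$,
$$ \gamma_n(C R H^{\circ}) \geq \prod_k F_2(R / r_k) \geq \prod_{k=1}^{\infty} \left( 1 - \frac{1}{(2 + k/n)^2} \right) \geq e^{-n}. $$
Hence $|H^{\circ}|^{1/n} \geq c/R$. The corollary follows from the Santal\'o inequality $|H|^{1/n} |H^{\circ}|^{1/n} \leq C/n$; see \cite[Theorem 1.3.4]{BGVV}.
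\end{proof}

\medskip \noindent
{\Large \bf Appendix}

\medskip
We verify the two properties of the process (\ref{eq_sde}) that were stated in Section \ref{sec_process}. Since $\mu$ is log-concave, $\int e^{2r|x|} d\mu(x) < \infty$ for some $r > 0$. Regard the barycenter $a$ and the covariance $A$ as functions of $(\theta, Q)$, where a general symmetric matrix $Q$ is replaced by its positive part. These functions are locally Lipschitz on the open set
$$ \Omega = \{ |\theta| < r \} \cup \{ Q > 0 \}, $$
they are smooth where $Q > 0$, and $A$ is positive-definite. Hence (\ref{eq_sde}) has a unique strong solution up to the time $\zeta > 0$ at which it leaves every compact subset of $\Omega$. We have $Q_t > 0$ for $0 < t < \zeta$, so (\ref{eq_da}) and (\ref{eq_dA}) hold on this interval, and by continuity they hold starting from $t = 0$.

The operator norms of $J_t$ and of $A_t J_t$ are at most one. Therefore, on the event $\{ \zeta < \infty \}$, the processes $Q_t$ and $a_t$ almost surely converge as $t \uparrow \zeta$, and hence so does $\theta_t$. Since $Q_t$ is increasing, its limit is positive-definite. The limit point then lies in $\Omega$, contrary to the definition of $\zeta$. Thus $\zeta = \infty$ almost surely.

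Finally, by (\ref{eq_da}), for each $x$ the process $p_t(x)$ is a non-negative local martingale. Hence $\EE p_t(x) \leq p_0(x)$. Both sides have integral one, so they are equal almost everywhere, and $\EE \mu_t = \mu$.

\end{document}
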